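# Periodic waves of parabolic systems with conservation laws in several dimensions: stability, modulation and resolution into diffusion waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that diffusive spectral stability implies nonlinear asymptotic stability for multiply periodic traveling waves of quasilinear parabolic systems of any order, in any dimension $d\ge2$, with any number of conservation laws. Perturbations may decay at the critical rate $1/|x|$. We show that solutions are slow modulations of the wave and that their local parameters obey a second-order Whitham system. For critical data with a homogeneous tail, these parameters resolve into finitely many self-similar nonlinear diffusion waves, one for each hyperplane in the characteristic variety. We assume neither constant multiplicity nor symmetrizability. As an application, we prove the nonlinear stability on the whole space of hexagonal and body-centered cubic phase-field crystals.

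## 1. Introduction

Melinand and Rodrigues [MR] proposed to build, for multidimensional periodic waves of parabolic systems, a theory as complete as the one-dimensional one. Spectral stability should imply nonlinear stability, and the large-time dynamics should be identified. They achieved this for reaction-diffusion-advection systems on the plane. They left two tasks open [MR, §1.4]: to allow conservation laws, and to check the spectral assumptions in concrete bifurcations. We solve the first problem for parabolic systems in all dimensions, and carry out the second for phase-field crystals.

We consider
$$\partial_tW=\sum_{j=1}^d\partial_jF_j[W]+f[W],\qquad W(t,x)\in\mathbb R^N,\quad x\in\mathbb R^d,\quad d\ge2,\tag{1.1}$$
where $F_j[W]$ and $f[W]$ are smooth functions of the derivatives $\partial^\alpha W$, $|\alpha|\le 2b-1$. The first $m\ge0$ equations are conservation laws: $Pf\equiv0$, where $P$ projects on the first $m$ coordinates. The class includes viscous conservation laws, chemotaxis systems, and the Kuramoto–Sivashinsky, Cahn–Hilliard and nondegenerate thin-film equations.

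Fix a smooth periodic traveling wave. The form (1.1) is preserved by linear changes of $x$, by passing to a moving frame, and by adding constants to $W$ and $F_j$. We may therefore assume that the wave is a steady $\mathbb Z^d$-periodic solution $U$, with
$$\mathcal MU=\mathcal MF_j[U]=0,\qquad\text{where}\quad\mathcal Mg:=P\int_{\mathbb T^d}g,\quad\mathbb T^d=\mathbb R^d/\mathbb Z^d.\tag{1.2}$$
Let $L$ be the linearization of the right-hand side of (1.1) at $U$. By parabolicity we mean that the principal symbol of $-L$, of order $2b$, has positive definite Hermitian part. Phases take values in $\mathcal T=\{a:a\cdot\nabla U\equiv0\}^\perp$. Our main interest is $\mathcal T=\mathbb R^d$, but plane waves and columnar patterns are allowed.

The nonlinear theory of such waves goes back to Schneider [S]. With conservation laws, stability and Whitham asymptotics in one dimension are due to Johnson, Noble, Rodrigues and Zumbrun [JNRZ]. In several dimensions, Oh and Zumbrun [OZ] and Johnson and Zumbrun [JZ1, JZ2] treated plane waves under localized perturbations. We know of no earlier general theorem for multiply periodic waves with conservation laws.

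Two obstacles separate this problem from [MR]. Conservation laws generically create a Jordan block at the zero eigenvalue. Moreover, the averaged system now has up to $d+m$ equations, whose characteristics may cross. The classification of hyperbolic systems of two equations in two variables, on which the refined asymptotics of [MR] rest, is then unavailable. We avoid diagonalization altogether until the last step of the asymptotic analysis, where it is needed only for almost every frequency.

### 1.1. Stability

Write the Bloch decomposition as $g(x)=\int_{\mathbb B}e^{i\xi\cdot x}\check g(\xi,x)\,d\xi$, with $\mathbb B=[-\pi,\pi]^d$ and $\check g(\xi,\cdot)$ periodic. Let $L_\xi=e^{-i\xi\cdot x}Le^{i\xi\cdot x}$ act on $L^2(\mathbb T^d)$, and set
$$|g|_\xi=|\xi|\,\|g\|_{L^2(\mathbb T^d)}+|\mathcal Mg|.$$
We define diffusive spectral stability by two conditions.

**(D1)** There are $C,\theta>0$ such that $|e^{tL_\xi}g|_\xi\le Ce^{-\theta t|\xi|^2}|g|_\xi$ for all $g$, all $t\ge0$ and all $\xi\in\mathbb B\setminus\{0\}$.

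**(D2)** The spectrum of $L_0$ lies in $\{\operatorname{Re}\lambda<0\}\cup\{0\}$, and $0$ has the smallest possible algebraic multiplicity, $m+\dim\mathcal T$.

When $m=0$ these are the conditions of [MR]. The weight compares means with phase gradients, as in [JZ1, JNRZ], and thereby accommodates the Jordan block. Proposition 4.1 shows that (D1) amounts to spectral stability for $\xi\neq0$ together with low-frequency diffusive stability of the averaged system. If that system is strictly hyperbolic, (D1) reduces to $\operatorname{Re}\sigma(L_\xi)\le-\theta|\xi|^2$.

Following [DSSS, JNRZ, MR], we describe solutions through a phase $\phi(t,x)\in\mathcal T$. We pull $W$ back as a density, so that conservation laws survive:
$$\Phi=\mathrm{Id}-\phi,\qquad U+V=\det(I-D\phi)\;W\circ\Phi.\tag{1.3}$$

Fix an integer $s>3b+d/2$ and a localization exponent $q\in[1,d]$. Put
$$\|g\|_{\mathcal X_q}=\sup_{\rho>0}\|\check g\|_{L^{q'}(\{\xi\in\mathbb B:\ \rho\le|\xi|\le2\rho\};\,H^s(\mathbb T^d))},\qquad\gamma_p=\frac d2\Big(\frac1q-\frac1p\Big).$$
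Thus $W^{s+d,1}\subset\mathcal X_1$ and $H^s\subset\mathcal X_2$. The critical space $\mathcal X_d$ also contains the smooth functions that are homogeneous of degree $-1$ for large $|x|$. When $d=2$, it contains the gradients of the phase sinks and sources of [MR], namely of sublinear $\phi_0$ with $\Delta\phi_0\in L^1\cap H^{s-1}$.

**Theorem 1.1 (Stability).** *Assume (D1)–(D2). Let $W_0,V_0,\phi_0$ be related by (1.3), with*
$$E_0:=\|V_0\|_{\mathcal X_q}+\|D\phi_0\|_{\mathcal X_q}$$
*small enough. Then (1.1) has a global classical solution with datum $W_0$. There is a phase $\phi$, with $\phi(0)=\phi_0$, such that for $2\le p\le\infty$, $p>q$,*
$$\|W(t)\circ\Phi(t)-U\|_{W^{2b,p}}+\|D\phi(t)\|_{W^{2b,p}}+\|\partial_t\phi\|_{L^2(t,t+1;L^p)}\le C_pE_0(1+t)^{-\gamma_p}.$$
*If $q<d$, there is also a constant $\phi_\infty$, equal to zero when $\phi_0=0$, such that*
$$\|W(t)-U(\cdot+\phi_\infty)\|_{L^\infty}\le CE_0(1+t)^{\frac12-\frac d{2q}}.$$

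### 1.2. Modulational behavior

Nearby periodic waves are parametrized by $z=(K,M)$, where $K:\mathbb R^d\to\mathcal T$ is a small linear map and $M\in P\mathbb R^N$ is small (Proposition 3.1). The wave $W^z$ satisfies
$$W^z\big(t,(I-K)x-\Omega(z)t\big)=\mathcal U(x;z),\qquad\det(I-K)\,\mathcal M\mathcal U(\cdot;z)=M,$$
with $\mathcal U(\cdot;z)$ periodic. Thus $K$ is the distortion of the lattice and $M$ is the mass per cell.

For the solution of Theorem 1.1 we define local parameters by
$$z(t,x)=(D\phi,M)(t,x),\qquad\hat M=\mathbf 1_{\mathbb B}P\hat V.$$

**Theorem 1.2 (Modulational behavior).** *In the setting of Theorem 1.1, for every $0<\kappa<1/2$,*
$$\|W(t)\circ\Phi(t)-\mathcal U(\cdot\,;z(t,\cdot))\|_{L^p}\le C_{p,\kappa}E_0(1+t)^{-\gamma_p-\kappa}.$$

### 1.3. Averaged systems

Let $\langle\cdot\rangle$ denote the spatial average, and set
$$\bar F_j(z)=\det(I-K)\sum_i\big((I-K)^{-1}\big)_{ji}\,P\big\langle F_i[W^z]-\Omega_i(z)W^z\big\rangle.$$
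In coordinates attached to the pattern, Whitham's equations are $\partial_tK=D(\Omega(z))$ and $\partial_tM=\sum_j\partial_j\bar F_j(z)$. We expand their fluxes as
$$\mathbf F_j(z):=\big(\Omega(z)\otimes e_j,\bar F_j(z)\big)=\mathbf A_jz+\mathbf Q_j(z,z)+O(|z|^3).\tag{1.4}$$
With the viscosity matrices $\mathbf B_{jk}$ defined in (4.1), consider
$$\partial_tz^W=\sum_j\partial_j\big(\mathbf A_jz^W+\mathbf Q_j(z^W,z^W)\big)+\sum_{j,k}\mathbf B_{jk}\partial_j\partial_kz^W-\mu\Delta^2z^W,\tag{1.5}$$
with datum $\hat z_0=\mathbf 1_{\mathbb B}(\widehat{D\phi_0},P\hat V_0)$. Here $\mu$ is any large fixed constant. Its only purpose is to remove the high-frequency ill-posedness from which second-order averaged systems may suffer [MR, Appendix D].

**Theorem 1.3 (Whitham system).** *In the setting of Theorem 1.1, let $0<\kappa<1/2$ and let $E_0$ be small enough. Then (1.5) has a global solution, and*
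$$\|z(t)-z^W(t)\|_{L^p}\le C_{p,\kappa}E_0(1+t)^{-\gamma_p-\kappa}.$$
*If $\kappa\le\frac d{2q}-\frac12$, the same holds with the quadratic terms deleted from (1.5).*

The dynamics is thus asymptotically linear when $q<d$. To describe the critical case, we let
$$\mathbf A(\xi)=\sum_j\xi_j\mathbf A_j\quad\text{and}\quad\mathbf B(\xi)=\sum_{j,k}\xi_j\xi_k\mathbf B_{jk}$$
act on $\mathcal E_\xi=\{(a\otimes\xi,M):a\in\mathcal T+i\mathcal T,\ M\in P\mathbb C^N\}$. This space expresses that $K$ is a gradient.

Let $\mathcal C$ be the finite, possibly empty, set of $c\in\mathbb R^d$ such that $-c\cdot\xi$ is an eigenvalue of $\mathbf A(\xi)$ for every $\xi\ne0$. Let $\Pi_c(\xi)$ be the corresponding spectral projector, also viewed as a Fourier multiplier.

**Theorem 1.4 (Resolution into diffusion waves).** *In the setting of Theorem 1.1, let $q=d$ and let $E_0$ be small enough. Assume that, for some function $\mathbf a$ homogeneous of degree $1-d$,*
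$$\|\hat z_0-\mathbf a\|_{L^{d'}(\rho\le|\xi|\le2\rho)}\to0\qquad\text{as }\rho\to0.\tag{1.6}$$
*Then for each $c\in\mathcal C$ the problem*
$$\partial_ty=\Pi_c\Big(\sum_{j,k}\mathbf B_{jk}\partial_j\partial_ky+\sum_j\partial_j\mathbf Q_j(y,y)\Big),\qquad\hat y(0)=\Pi_c\mathbf a,\tag{1.7}$$
*has a unique small mild solution. It has the form $t^{-1/2}Y_c(x/\sqrt t)$, and it vanishes if and only if $\Pi_c\mathbf a=0$. For $d<p<\infty$,*
$$\Big\|z(t)-\sum_{c\in\mathcal C}\frac1{\sqrt t}\,Y_c\Big(\frac{\cdot-ct}{\sqrt t}\Big)\Big\|_{L^p}=o(t^{-\gamma_p})\qquad\text{as }t\to\infty.$$

Condition (1.6) is automatic for planar phase sinks and sources with $W_0\circ\Phi_0-U\in H^s$, and $\mathbf a$ then depends only on $\int\Delta\phi_0$.

The theorem is a multidimensional periodic counterpart of the decomposition into Burgers waves near constant states [LZ]. In general $\Pi_c$ is nonlocal. For the acoustic system it is the Leray projector (compare [HZ]), so (1.7) is an equation of Navier–Stokes type. The distinction between flat and curved characteristic sheets is borrowed from diffractive geometric optics [JMR, La].

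### 1.4. Stable crystals

After scaling the amplitude, the phase-field crystal equation of Elder and Grant [EG] reads
$$\partial_tu=\Delta\big((1+\Delta)^2u+\varepsilon^2(u^3-u)\big).\tag{1.8}$$
Let $\Lambda^*$ be the triangular lattice if $d=2$ and the face-centered cubic lattice if $d=3$. Normalize it so that the set $S$ of its shortest nonzero vectors lies on the unit sphere.

**Theorem 1.5 (Phase-field crystals).** *Assume that $d=2$ and $\frac1{51}<\psi^2<\frac5{12}$, or that $d=3$ and $\frac5{27}<\psi^2<\frac5{11}$. For small $\varepsilon>0$, equation (1.8) has a steady solution of mean $\psi$,*
$$\psi+A\sum_{k\in S}e^{ik\cdot x}+O(\varepsilon^2),\qquad A\ne0,$$
*which is respectively hexagonal or body-centered cubic. It satisfies (D1)–(D2) with $m=1$ and $\mathcal T=\mathbb R^d$. Hence Theorems 1.1–1.4 apply to $W=u-\psi$.*

Both intervals are sharp for these branches as $\varepsilon\to0$. The upper endpoint is a fold, and below the lower endpoint $L_0$ has a positive eigenvalue.

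### 1.5. Perspectives, outline and notation

*Perspectives.* We do not treat partially parabolic systems or incompressibility constraints. Nor do we give a rate in Theorem 1.4, since it depends on the curvature of the characteristic variety. In particular, the sharp dispersive rates of [MR] for two phase equations are not contained in our statements.

*Outline.* Sections 2 and 3 prove Theorems 1.1 and 1.2. Section 4 proves Theorems 1.3 and 1.4, and Appendix A proves Theorem 1.5. The functional framework combines convolution estimates for Bloch transforms [S], Kato's time weights [K], and Fourier-side spaces for homogeneous data [CK].

*Notation.* We write $p'$ for the conjugate exponent, $(a\otimes\xi)_{ij}=a_i\xi_j$, and $\varrho=\min(|\xi|,1)$. Fourier transforms are normalized by $g=\int e^{i\xi\cdot x}\hat g\,d\xi$, so that $\check g(\xi,x)=\sum_{k\in2\pi\mathbb Z^d}e^{ik\cdot x}\hat g(\xi+k)$. A subscript $\xi$ on a periodic differential operator denotes its Bloch symbol. The constant $\theta>0$ may be decreased finitely many times.

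## 2. Stability

### 2.1. Introducing phases

Set $K=D\phi$, $\Omega=\partial_t\phi$, $J=\det(I-K)$ and $\mathsf A=(I-K)^{-1}$. We have
$$(\partial_iW)\circ\Phi=\sum_j\mathsf A_{ji}\partial_j(W\circ\Phi),\qquad\sum_j\partial_j(J\mathsf A_{ji})=0,\qquad\partial_tJ=-\sum_{i,j}\partial_j(J\mathsf A_{ji}\Omega_i).$$
Hence, with $\mathcal F_j=\sum_iJ\mathsf A_{ji}\big(F_i[W]\circ\Phi-\Omega_i\,W\circ\Phi\big)$,
$$\partial_tV-\sum_j\partial_j\mathcal F_j-Jf[W]\circ\Phi=J\Big(\partial_tW-\sum_j\partial_jF_j[W]-f[W]\Big)\circ\Phi.\tag{2.1}$$

The quantities $\mathcal F_j$ and $Jf[W]\circ\Phi$ depend only on $Z=(V,K,\Omega)$ and, periodically, on $x$. They are smooth in the derivatives of $(V,K)$ of order at most $2b-1$. They are affine in $\Omega$, whose coefficient involves no derivative of $(V,K)$. Let $Q_j$ and $R$ be what remains of them after subtracting their constant and linear parts at $Z=0$. We write $\mathcal N(Z)=(Q,R)$ and denote its quadratic part by $\mathcal N_2(Z,Z)$.

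To first order, (1.3) gives $W=U+g$ with $g=V+\sum_j\partial_j(\phi_jU)$. The linear part of (2.1) is therefore $(\partial_t-L)g$. As long as $\|K\|_{L^\infty}<1$, system (1.1) is equivalent to
$$(\partial_t-L)g=\sum_j\partial_jQ_j+R,\qquad PR=0.\tag{2.2}$$

Let $L^j$ be the linearization of $F_j$ at $U$. By translation invariance and the Leibniz rule, there are periodic differential operators $G,G^j$ such that
$$L(\phi\cdot\nabla U)=GK,\qquad L^j(\phi\cdot\nabla U)=\phi\cdot\nabla(F_j[U])+G^jK.\tag{2.3}$$
In particular the left-hand side of (2.2) also involves only $Z$.

### 2.2. Linear estimates

The range of $L_0$ lies in $\ker\mathcal M$, which has codimension $m$. By (D2), the generalized kernel of $L_0$ in $\ker\mathcal M$ thus consists of the functions $a\cdot\nabla U$. Let $\mathcal Y$ be its spectral complement in $\ker\mathcal M$. Every periodic $g$ splits as
$$g=(\ell g)\cdot\nabla U+\mathcal Mg+\varpi g,\qquad\ell g\in\mathcal T+i\mathcal T,\quad\varpi g\in\mathcal Y.$$
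On $\mathcal Y$ the operator $L_0$ has an inverse $L_0^{-1}$. Since its semigroup is analytic, we may assume that $\|e^{tL_0}\|\le Ce^{-2\theta t}$ there.

For a constant $z=(K,M)$, define
$$hz=-L_0^{-1}\varpi(G_0K+L_0M),\qquad\Omega^1z=\ell(G_0K+L_0M),$$
$$V^1z=M+hz-(\operatorname{tr}K)U,\qquad Z^1z=(V^1z,K,\Omega^1z).$$

Fix $\xi\in\mathbb B\setminus\{0\}$ and a periodic forcing $\mathcal N=(Q,R)$ with $PR=0$. The Bloch form of (2.2) is
$$\partial_tg=L_\xi g+H_\xi,\qquad H_\xi=\sum_j(\partial_j+i\xi_j)Q_j+R.\tag{2.4}$$
We introduce slow and fast unknowns
$$\zeta=(\zeta^K,\zeta^M)=(i\,\ell g\otimes\xi,\ \mathcal Mg)\in\mathcal E_\xi,\qquad w=\varpi g-h\zeta\in\mathcal Y.$$
By (2.3), $L_\xi g=G_\xi\zeta^K+L_\xi(\zeta^M+h\zeta+w)$. Equation (2.4) becomes
$$\partial_t\zeta=\sum_ji\xi_j\Xi_j,\qquad\partial_tw=\varpi(L_\xi g+H_\xi)-h\,\partial_t\zeta,$$
where
$$\Xi_j=\Big(\ell(L_\xi g+H_\xi)\otimes e_j,\ \ \mathcal M\big[G^j_\xi\zeta^K+L^j_\xi(\zeta^M+h\zeta+w)+Q_j\big]\Big).\tag{2.5}$$

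These expressions are linear in $(\zeta,w,\mathcal N)$ and polynomial in $i\xi$. Expanding them at $\xi=0$ defines real linear maps $\mathbf A_j,\alpha_{jk},\beta_j,\omega_k$ such that
$$\Xi_j=\mathbf A_j\zeta+\sum_ki\xi_k\alpha_{jk}\zeta+\beta_jw+(\ell H_0\otimes e_j,\mathcal MQ_j)+O(|\xi|\mathsf r),\tag{2.6}$$
$$\partial_tw=L_0w+\sum_ki\xi_k\omega_k\zeta+\varpi H_0+O(|\xi|\mathsf r).\tag{2.7}$$
Here $\mathsf r=|\xi||\zeta|+\|w\|_{H^s}+\|\mathcal N\|_{H^{s-2b+1}}$, and the last remainder is measured in $\mathcal Y\cap H^{s-2b}$. The expansions also hold with $s$ replaced by $2b$. Proposition 3.1 will identify $\mathbf A_j$ with the matrix in (1.4).

We now construct $Z$ from the data and the forcing. Since $K_0=D\phi_0$ is a gradient, for $\xi\ne0$ there is a unique periodic $\check\phi_0$ whose Bloch gradient is $\check K_0$. Solve (2.4) with $g(0)=\check V_0+\sum_j(\partial_j+i\xi_j)(\check\phi_{0,j}U)$, and set
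$$\check\phi=\ell g+e^{-t}\big(\check\phi_0-\ell g(0)\big),\qquad\check V=g-\sum_j(\partial_j+i\xi_j)(\check\phi_jU).\tag{2.8}$$
Let $\check K$ be the Bloch gradient of $\check\phi$, and let $\check\Omega=\partial_t\check\phi$. Then $\check Z$ solves the Bloch form of (2.2) with the prescribed data.

On $I_n=[n,n+1]$ we use the Hilbert spaces
$$\mathbb E_n=L^2(I_n;H^s)\cap H^1(I_n;H^{s-2b}),\qquad\mathbb F_n=L^2(I_n;H^{s-2b+1}),\qquad\mathbb G_n=\mathbb E_n\times\mathbb E_n\times\mathbb F_n.$$
Note that $\mathbb E_n\subset C^0(I_n;H^{s-b})\subset C^0(I_n;C^{2b})$.

Put $\delta_0=\|(\check V_0,\check K_0)\|_{H^s}$ and $\nu_n=\|\mathcal N\|_{\mathbb F_n}$, and define
$$(\mathcal D_\sigma\nu)_n=\sum_{l=0}^n\varrho^\sigma e^{-\theta(n-l)\varrho^2}\nu_l,$$
$$\Theta_n=e^{-\theta n\varrho^2}\delta_0+(\mathcal D_1\nu)_n,\qquad\Upsilon_n=\varrho\,\Theta_n+e^{-\theta n}\delta_0+\sum_{l=0}^ne^{-\theta(n-l)}\nu_l.$$

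**Proposition 2.1.** *Uniformly in $\xi$ and $n$,*
$$\|\zeta\|_{H^1(I_n)}\lesssim\Theta_n,\qquad\|w\|_{\mathbb E_n}+\|\check Z-Z^1\zeta\|_{\mathbb G_n}\lesssim\Upsilon_n,\qquad|\zeta(0)-\hat z_0|\lesssim\varrho\,\delta_0.$$

*Proof.* We have $|\xi||\hat\phi_0|+\|\check\phi_0-\hat\phi_0\|_{H^{s+1}}\lesssim\delta_0$, so that $g(0)=\hat\phi_0\cdot\nabla U+O(\delta_0)$ in $H^s$. Together with $\mathcal MU=0$, this gives the last claim and
$$|\xi|\,\|g(0)\|_{H^s}+|\mathcal Mg(0)|+\|w(0)\|_{H^s}+\|\check\phi_0-\ell g(0)\|_{H^{s+1}}\lesssim\delta_0.$$

Because $PR=0$, we have $|H_\xi|_\xi\lesssim|\xi|\,\|\mathcal N\|_{H^1}$. Duhamel's formula and (D1) then give $\sup_{I_n}|g|_\xi\lesssim\Theta_n$.

We next use the standard parabolic estimate, a consequence of Gårding's inequality:
$$\|g\|_{\mathbb E_n}\lesssim\|g\|_{L^2(n-1,n+1;L^2)}+\|(\partial_t-L_\xi)g\|_{L^2(n-1,n+1;H^{s-2b})}.\tag{2.9}$$
It is uniform in $\xi\in\mathbb B$. For $n=0$ the interval is $I_0$ and one adds $\|g(0)\|_{H^s}$. It yields $\varrho\|g\|_{\mathbb E_n}\lesssim\Theta_n$. Since $|\partial_t\mathcal Mg|\lesssim|\xi|(\|g\|_{H^{2b}}+\|Q\|_{L^2})$, we obtain
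$$\|\zeta\|_{H^1(I_n)}+\varrho\|w\|_{\mathbb E_n}\lesssim\Theta_n.\tag{2.10}$$

Now apply to (2.7) the decay of $e^{tL_0}$ on $\mathcal Y$, followed by (2.9):
$$\|w\|_{\mathbb E_n}\lesssim e^{-2\theta n}\delta_0+\sum_{l\le n}e^{-2\theta(n-l)}\big(\varrho\Theta_l+\varrho\|w\|_{\mathbb E_l}+\nu_l\big).\tag{2.11}$$
Both $X=\Theta$ and $X=\Upsilon$ satisfy $X_l\le e^{\theta(n-l)}X_n$, hence $\sum_{l\le n}e^{-2\theta(n-l)}X_l\lesssim X_n$. Inserting (2.10) in (2.11) gives $\|w\|_{\mathbb E_n}\lesssim\Theta_n+\Upsilon_n$. Inserting this improved bound gives $\|w\|_{\mathbb E_n}\lesssim\Upsilon_n$.

Finally, up to terms of size $e^{-t}\delta_0$, formula (2.8) gives $\check V=V^1\zeta+w$, $\check K=\zeta^K$ and $\check\Omega=\ell(L_\xi g+H_\xi)=\Omega^1\zeta+O(\mathsf r)$. ∎

### 2.3. Nonlinear estimates

For a sequence $u=(u_n)$ of nonnegative functions of $\xi$, set
$$[u]_{r,\kappa}=\sup_{n\ge0}\ \sup_{r\le p\le\infty}(1+n)^{\gamma_p+\kappa}\|u_n\|_{L^{p'}}.$$
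Functions defined on $\mathbb B$ are extended by zero. The averaging $u\mapsto\sum_{l\le n}e^{-\theta(n-l)}u_l$ is bounded for each of these norms.

**Lemma 2.2.**

1. *If $r>q$ and $\sigma\ge0$, then $[\varrho^\sigma e^{-\theta n\varrho^2}\delta_0]_{r,\sigma/2}\lesssim E_0$.*
2. *For convolution in $\xi$, on $\mathbb R^d$ or on the torus $\mathbb B$, we have $[u*v]_{q,\kappa+\kappa'+d/(2q)}\le[u]_{2q,\kappa}[v]_{2q,\kappa'}$.*
3. *If $r\ge q$, $\kappa\ge0$, $\gamma_r+\kappa<1$ and $0\le\sigma<2$, then $[\mathcal D_\sigma u]_{r,\kappa+\sigma/2-1}\lesssim[u]_{r,\kappa}$.*

*Proof.* (1) Hölder's inequality on dyadic shells bounds the $L^{p'}$ norm by a multiple of $E_0\sum_\rho\rho^{\sigma+2\gamma_p}e^{-\theta n\min(\rho,1)^2}$, where $\rho\lesssim1$ is dyadic. The claim follows since $\gamma_p\ge\gamma_r>0$.

(2) Use $L^{(2p)'}*L^{(2p)'}\subset L^{p'}$ and $2\gamma_{2p}=\gamma_p+d/(2q)$.

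(3) On $|\xi|\ge1$ the operator is the averaging above. On $|\xi|\le1$, Hölder's inequality from $L^{r'}$ to $L^{p'}$ bounds the terms $l\le n/2$ by a multiple of
$$[u]_{r,\kappa}\,(1+n)^{-\sigma/2-\gamma_p+\gamma_r}\sum_{l\le n/2}(1+l)^{-\gamma_r-\kappa}.$$
The other terms are bounded by a multiple of $[u]_{r,\kappa}(1+n)^{-\gamma_p-\kappa}\sum_{l\le n}(1+n-l)^{-\sigma/2}$. Both expressions have the claimed size. ∎

Define $\|Z\|=\big[\,\|\check Z\|_{\mathbb G_n}\big]_{2q,0}$ and $\|\mathcal N\|_\kappa=\big[\,\|\check{\mathcal N}\|_{\mathbb F_n}\big]_{q,\kappa}$.

**Lemma 2.3.** *If $Z$ and $Z'$ are real and small in this norm, then*
$$\|\mathcal N(Z)-\mathcal N(Z')\|_{1/2}\lesssim(\|Z\|+\|Z'\|)\|Z-Z'\|,\qquad\|\mathcal N(Z)-\mathcal N_2(Z,Z)\|_1\lesssim\|Z\|^3.$$

*Proof.* Consider the spaces $\mathbb G_n$ and $\mathbb F_n$ over the cube $(-1,1)^d$. The derivatives of $(V,K)$ of order at most $2b-1$ lie in $\mathbb F_n\cap L^\infty$. By Moser's inequalities this is a Banach algebra on which smooth functions act smoothly. The coefficient of $\Omega$ lies in the algebra $L^\infty(I_n;H^{s-2b+1})$, which multiplies $\mathbb F_n$. Therefore $\mathcal N$ is a smooth map from a neighborhood of $0$ in $\mathbb G_n$ to $\mathbb F_n$, uniformly in $n$.

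For $\lambda\in\mathbb Z^d$, let $Z_\lambda$ be the restriction of $Z(\cdot,\cdot+\lambda)$ to the cube. Then
$$Z_\lambda=\int_{\mathbb B}e^{i\xi\cdot\lambda}\,\big(e^{i\xi\cdot x}\check Z\big)\,d\xi.$$
We call $e^{i\xi\cdot x}\check Z$ the generating function of the sequence $(Z_\lambda)$. Its norm on the cube is equivalent to the periodic norm of $\check Z$. Conversely, since the cubes overlap, a generating function of the restrictions of a function is always $e^{i\xi\cdot x}$ times its Bloch transform.

By locality, $\mathcal N(Z)_\lambda=\mathcal N(Z_\lambda)$. Expand $\mathcal N$ by Taylor's formula, with a remainder of order $k_0=2d+2$.

The generating function of the term of degree $k$ is bounded by the $k$-fold periodic convolution of $\|\check Z\|_{\mathbb G_n}$. We apply Lemma 2.2(2) to two factors and put the others in $L^1$. This gains $(1+n)^{-(k-1)d/(2q)}$ over the rate $\gamma_p$, and $d/(2q)\ge1/2$.

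For the remainder we use the Hausdorff–Young inequality for Hilbert-valued Fourier series. Since $k_0\ge2q\ge2$,
$$\sum_\lambda\|Z_\lambda\|_{\mathbb G_n}^{k_0}\le\Big(\sum_\lambda\|Z_\lambda\|_{\mathbb G_n}^{2q}\Big)^{k_0/(2q)}\lesssim(1+n)^{-k_0d/(4q)}\|Z\|^{k_0}.$$
This bounds its generating function in $L^\infty(\mathbb B)$, and $k_0d/(4q)\ge\gamma_\infty+1$.

For differences, one factor in each term is replaced by $Z-Z'$. For the remainder this follows from the mean value inequality. ∎

### 2.4. Nonlinear stability: proof of Theorem 1.1

To a real $Z$ associate the solution (2.8) with forcing $\mathcal N(Z)$. It is real, because the construction commutes with conjugation combined with $\xi\mapsto-\xi$. By Proposition 2.1 and Lemmas 2.2 and 2.3, its norm is at most $C(E_0+\|Z\|^2)$. The same estimates for differences show that the map is a contraction of the ball of radius $2CE_0$ when $E_0$ is small.

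The fixed point satisfies $[\nu]_{q,1/2}\lesssim E_0^2$. Since $\varrho\mathcal D_1\nu\le\mathcal D_\sigma\nu$ for $\sigma<2$, Lemma 2.2 gives
$$[\Theta]_{r,0}+[\Upsilon]_{r,\kappa}\le C_{r,\kappa}E_0\qquad\text{for all }r>q,\ 0\le\kappa<\tfrac12.\tag{2.12}$$

The Bloch integral defining $Z$ converges absolutely. Hence $Z$ solves (2.2) and $\partial_tK=D\Omega$. Set $\phi=\phi_0+\int_0^t\Omega$, so that $D\phi=K$. The Hausdorff–Young inequality turns $\|\check Z\|_{\mathbb G_n}\lesssim\Theta_n+\Upsilon_n$ into the stated $L^p$ bounds. For $\Omega$, one first exchanges the $L^{p'}_\xi$ and $L^2_t$ norms by Minkowski's inequality.

As $K$ is uniformly small, $\Phi(t)$ is a diffeomorphism. Formula (1.3) thus defines a solution of (1.1). It is classical because its spatial derivatives up to order $2b$ are continuous.

If $q<d$, pick $p\in(q,d)$ and split the following integral at $|\xi|=(1+n)^{-1/2}$, using the $L^{p'}$ bound inside and the $L^1$ bound outside:
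$$\int_{\mathbb B}|\xi|^{-1}(\Theta_n+\Upsilon_n)\,d\xi\lesssim E_0(1+n)^{\frac12-\frac d{2q}}.$$
The Bloch integral of $\check\phi$ therefore converges and obeys this bound. It has the same space and time derivatives as $\phi$, so it equals $\phi-\phi_\infty$ for a constant $\phi_\infty$. The last claim of the theorem follows. ∎

## 3. Modulational behavior

### 3.1. Profile equations

For a periodic forcing $\mathcal N=(Q,R)$, with $H_0=\sum_j\partial_jQ_j+R$, define
$$\Gamma_j\mathcal N=(\ell H_0\otimes e_j,\mathcal MQ_j)-\beta_jL_0^{-1}\varpi H_0.$$

**Proposition 3.1.** *Assume (D2). There is a smooth family of waves as in §1.2, with $\det(I-K)\,\mathcal U(\cdot;z)=U+V^1z+O(|z|^2)$. Expansion (1.4) holds with the matrices $\mathbf A_j$ of (2.6) and with*
$$\mathbf Q_j(z,z)=\Gamma_j\mathcal N_2(Z^1z,Z^1z).\tag{3.1}$$

*Proof.* Take $\phi=Kx+\Omega t$ and $V=V^1z+w$, with $\Omega\in\mathcal T$ constant and $w\in\mathcal Y\cap H^s$ independent of time. Then $\mathcal MV=M$.

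The image of (2.1) under $\mathcal M$ vanishes identically, since $\mathcal F_j$ is periodic. The other two components of (2.2) are
$$\Omega=\Omega^1z+\ell H_0,\qquad L_0w+\varpi H_0=0.$$
Since $\mathcal N$ is at least quadratic, the implicit function theorem solves them for small $z$, with $Z=Z^1z+O(|z|^2)$.

By (2.3), the linear part of $\mathcal F_j$ is
$$G^jK+L^j\big(V+(\operatorname{tr}K)U\big)-\Omega_jU+\sum_i(K_{ji}-\delta_{ij}\operatorname{tr}K)F_i[U].$$
By (1.2), $\mathcal M$ annihilates the last two terms and the constant part of $\mathcal F_j$. Hence $\mathbf F_j(z)=(\Omega\otimes e_j,\mathcal M\mathcal F_j)$ is the polynomial (2.5) evaluated at $\xi=0$ and $\zeta=z$. Inserting $w=-L_0^{-1}\varpi H_0$ in (2.6) gives $\mathbf F_j(z)=\mathbf A_jz+\Gamma_j\mathcal N(Z)$, and (3.1) follows. ∎

### 3.2. Proof of Theorem 1.2

Let $\tilde z$ have Fourier transform $\mathbf 1_{\mathbb B}\zeta$. The Bloch transform of $Z^1\tilde z$ is $Z^1\zeta$. Moreover $\hat M=\mathcal M\check V$ on $\mathbb B$, and $\mathcal MV^1\zeta=\zeta^M$. Proposition 2.1 and (2.12) therefore give
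$$\|V(t)-V^1\tilde z(t)\|_{L^p}+\|z(t)-\tilde z(t)\|_{L^p}\lesssim E_0(1+t)^{-\gamma_p-\kappa}.\tag{3.2}$$
By Proposition 3.1, $J\,(W\circ\Phi-\mathcal U(\cdot;z))=V-V^1z+O(|z|^2)$ pointwise. It remains to note that $\|z\|_{L^p}\|z\|_{L^\infty}\lesssim E_0^2(1+t)^{-\gamma_p-1/2}$. ∎

## 4. Averaged dynamics

### 4.1. Linear estimates

Define
$$\mathbf B_{jk}=\alpha_{jk}-\beta_jL_0^{-1}\omega_k,\qquad\zeta^\sharp=\zeta-\sum_ji\xi_j\beta_jL_0^{-1}w.\tag{4.1}$$
The first components of $\mathbf A_j,\alpha_{jk},\beta_j,\Gamma_j$ have the form $(\cdot)\otimes e_j$. Consequently $\mathbf A(\xi)$, $\mathbf B(\xi)$, $\sum_j\xi_j\mathbf Q_j$ and $\zeta^\sharp$ take values in $\mathcal E_\xi$.

By (2.6) and (2.7), the term $\beta_jw$ cancels from the equation for $\zeta^\sharp$:
$$\partial_t\zeta^\sharp=\big(i\mathbf A(\xi)-\mathbf B(\xi)\big)\zeta^\sharp+\sum_ji\xi_j\Gamma_j\mathcal N+O(|\xi|^2\mathsf r).\tag{4.2}$$

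**Proposition 4.1.** *Assume (D2). Then (D1) holds if and only if both of the following hold.*

1. *For every $\xi\in\mathbb B\setminus\{0\}$, $\sigma(L_\xi)\subset\{\operatorname{Re}\lambda<0\}$.*
2. *For some $C,\theta>0$, all small $\xi\neq0$ and all $t\ge0$, $|e^{t(i\mathbf A(\xi)-\mathbf B(\xi))}|\le Ce^{-\theta t|\xi|^2}$ on $\mathcal E_\xi$.*

*If $\mathbf A(\xi)$ has simple eigenvalues for all $\xi\ne0$, then (D1) is also equivalent to $\operatorname{Re}\sigma(L_\xi)\le-\theta|\xi|^2$ on $\mathbb B$ for some $\theta>0$.*

*Proof.* On compact subsets of $\mathbb B\setminus\{0\}$, (D1) is equivalent to (1) by analytic semigroup theory.

Let $\xi$ be small and $\mathcal N=0$. We have $|g|_\xi\simeq|\zeta|+|\xi|\|w\|_{L^2}$. The map $g\mapsto(\zeta,w)$ conjugates $L_\xi$ to a relatively bounded perturbation, of size $O(|\xi|)$, of $0\oplus L_0$ on $\mathcal E_\xi\times\mathcal Y$. The Riesz projector for the spectrum near zero is thus
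$$(\zeta,w)\mapsto(\zeta,0)+O\big(|\xi|(|\zeta|+\|w\|_{L^2})\big).$$
In particular it is uniformly bounded for $|\cdot|_\xi$.

On its kernel $|g|_\xi\simeq|\xi|\|w\|_{L^2}$, and the semigroup decays at a uniform exponential rate. On its range $\|w\|_{H^{2b}}\lesssim|\xi||\zeta|$, so $\zeta^\sharp$ is a coordinate with $|\zeta^\sharp|\simeq|g|_\xi$. By (4.2), the generator in this coordinate is $i\mathbf A(\xi)-\mathbf B(\xi)+O(|\xi|^3)$.

As in [MR, Appendix A], Gronwall's lemma shows that a bound $Ce^{-\theta t|\xi|^2}$ survives $O(|\xi|^3)$ perturbations of the generator, with a smaller $\theta$. This proves the first claim. Under the last assumption the generator is uniformly diagonalizable for small $\xi$, which proves the second. ∎

Choose $\mu$ so large that $\mu|\xi|^4\ge|\mathbf A(\xi)|+|\mathbf B(\xi)|+|\xi|^2$ outside the neighborhood where (2) holds. The linear propagator $\Sigma(t,\xi)$ of (1.5) then satisfies, on $\mathcal E_\xi$,
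$$|\Sigma(t,\xi)|\le Ce^{-\theta t|\xi|^2}\qquad\text{for all }\xi\ne0,\ t\ge0.\tag{4.3}$$

### 4.2. Whitham system: proof of Theorem 1.3

Write $\mathcal Q(u,v)=\sum_ji\xi_j\widehat{\mathbf Q_j(u,v)}$, so that (1.5) reads
$$\hat z^W(t)=\Sigma(t)\hat z_0+\int_0^t\Sigma(t-t')\mathcal Q(z^W,z^W)(t')\,dt'.$$
Put $u_n=\sup_{I_n}|\hat z^W|$. By (4.3), the integral is bounded on $I_n$ by $C\,\mathcal D_1(u*u)_n$. For $|\xi|\ge1$, the factor $|\xi|$ is absorbed by the time integration. Lemma 2.2 and the contraction principle give a solution with $[u]_{2q,0}\lesssim E_0$.

We next identify the forcing in (4.2). We claim that, on all of $\mathbb R^d$,
$$\big\|\mathbf 1_{\mathbb B}\Gamma_j\check{\mathcal N}-\widehat{\mathbf Q_j(\tilde z,\tilde z)}\big\|_{L^2(I_n)}\lesssim\varrho\nu_n+v_n,\qquad[v]_{q,\kappa+1/2}\lesssim E_0^2,\tag{4.4}$$
where $\mathcal N=\mathcal N(Z)$. We use generating functions as in Lemma 2.3 and make four replacements.

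1. Replacing $\check{\mathcal N}$ by its generating function $e^{i\xi\cdot x}\check{\mathcal N}$ costs $O(\varrho\nu_n)$.
2. Replacing $\mathcal N(Z_\lambda)$ by $\mathcal N_2(Z_\lambda,Z_\lambda)$ is allowed by Lemma 2.3.
3. The sequence $Z^1\tilde z(t,\lambda)$, in which $\tilde z$ is frozen at the lattice point $\lambda$, has generating function $Z^1\zeta$. This differs from that of $(Z_\lambda)$ by $O(\Upsilon_n)$. By (2.12) and Lemma 2.2(2), we may substitute it for $Z_\lambda$ in $\mathcal N_2$.
4. The resulting generating function is periodic in $x$. By (3.1), its image under $\Gamma_j$ is the periodization in $\xi$ of $\widehat{\mathbf Q_j(\tilde z,\tilde z)}$. The remaining error comes from the values of this transform outside $\mathbb B$. There $|\xi|\ge\pi$, so they are bounded by $C(\varrho\Theta_n)*\Theta_n\le C\Upsilon_n*\Theta_n$.

This proves (4.4). Extend $\zeta$ and $\zeta^\sharp$ by zero outside $\mathbb B$. By (4.2) and (4.4),
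$$\partial_t\zeta^\sharp=\big(i\mathbf A(\xi)-\mathbf B(\xi)-\mu|\xi|^4\big)\zeta^\sharp+\mathcal Q(\tilde z,\tilde z)+O(\varrho^2\Upsilon_n+\varrho v_n)$$
in $L^2(I_n)$, with an error supported in $2\mathbb B$. Moreover $\zeta^\sharp(0)=\hat z_0+O(\varrho\delta_0)$ and $|\zeta^\sharp-\zeta|\lesssim\Upsilon_n$ on $I_n$.

Duhamel's formula now bounds $\eta_n=\sup_{I_n}|\zeta-\hat z^W|$. For every $\sigma<2$,
$$\eta\lesssim\Upsilon+\mathcal D_\sigma\Upsilon+\mathcal D_1v+\mathcal D_1\big(\eta*(\Theta+u)\big).\tag{4.5}$$
Choose $r>q$ close to $q$. Choose $\kappa'<1/2$ and $\sigma<2$ with $\kappa'+\sigma/2-1\ge\kappa$. By Lemma 2.2(3) and (2.12), applied with $\kappa'$, the first three terms have $[\cdot]_{r,\kappa}$ norm $O(E_0)$. The last term has norm $O(E_0[\eta]_{2q,\kappa})$.

Restrict the suprema to $n\le n_0$, where they are finite, absorb the last term, and let $n_0\to\infty$. This gives $[\eta]_{2q,\kappa}\lesssim E_0$, and then $[\eta]_{r,\kappa}\lesssim E_0$ by (4.5). The Hausdorff–Young inequality and (3.2) prove the first assertion.

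If $\kappa+\frac12\le\frac d{2q}$, Lemma 2.2(2) allows us to include $\widehat{\mathbf Q_j(\tilde z,\tilde z)}$ itself in $v$. This proves the second assertion. ∎

### 4.3. Diffusion waves: proof of Theorem 1.4

Write $\|u\|_*=\|\hat u\|_{L^{(2d)'}}$. The scaling $u\mapsto\lambda u(\lambda^2t,\lambda x)$ preserves $\sup_tt^{1/4}\|u(t)\|_*$ and the quadratic terms. It replaces $\Sigma$ by
$$\Sigma_\lambda(t,\xi)=\exp t\big(i\lambda\mathbf A(\xi)-\mathbf B(\xi)-\mu\lambda^{-2}|\xi|^4\big),$$
which obeys (4.3) uniformly in $\lambda$. By Young's and Hölder's inequalities,
$$\big\|e^{-\theta t|\xi|^2}\mathcal Q(u,v)\big\|_{L^{(2d)'}}\lesssim t^{-3/4}\|u\|_*\|v\|_*.\tag{4.6}$$

*Step 1: averaging.* Letting $\lambda\to\infty$ in $\Sigma_\lambda(t/\lambda,\pm\xi)$ gives $|e^{it\mathbf A(\xi)}|\le C$ for all real $t$. Thus $\mathbf A(\xi)$ is diagonalizable with real eigenvalues $\tau$. Its projectors $\Pi_\tau$ are time averages of $e^{it(\mathbf A(\xi)-\tau)}$, so they are uniformly bounded.

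For fixed $\xi$, the matrix $e^{-i\lambda t\mathbf A}\Sigma_\lambda$ solves a linear differential equation. Its coefficient is bounded and converges weakly to $-\sum_\tau\Pi_\tau\mathbf B\Pi_\tau$. Hence, locally uniformly in $t$,
$$\Sigma_\lambda(t,\xi)=\sum_\tau e^{i\lambda t\tau}\bar\Sigma_\tau(t,\xi)+o(1),\qquad\bar\Sigma_\tau=e^{-t\Pi_\tau\mathbf B\Pi_\tau}\Pi_\tau.\tag{4.7}$$
In particular each $\bar\Sigma_\tau$ satisfies (4.3).

*Step 2: the profiles.* Write $\bar\Sigma_c$ when $\tau=-c\cdot\xi$. The mild form of (1.7) is
$$\hat y_c(t)=\bar\Sigma_c(t)\mathbf a+\int_0^t\bar\Sigma_c(t-t')\mathcal Q(y_c,y_c)(t')\,dt'.$$
By homogeneity and (1.6), $\mathbf a$ has $L^{d'}$ norm $O(E_0)$ on every dyadic shell. By (4.6), the equation has a unique small solution in the norm $\sup_tt^{1/4}\|y_c(t)\|_*$, of size $O(E_0)$. Uniqueness makes it self-similar.

The equation shows that $y_c=0$ exactly when $\Pi_c\mathbf a=0$. It also gives $\hat Y_c\in L^{p'}$ for $d<p<\infty$. Indeed, in $L^{p'}$ the factor $t^{-3/4}$ in (4.6) becomes $t^{-1/2-\gamma_p}$, which is locally integrable.

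*Step 3: radiation.* In the coordinates $(a,M)$ on $\mathcal E_\xi$, the entries of $\mathbf A(\xi)$ are polynomials. Outside a proper algebraic set, its distinct eigenvalues are therefore locally analytic, and the numbers $-c\cdot\xi$, $c\in\mathcal C$, are distinct.

If a local branch $\tau$ is affine, it is linear by homogeneity. It is then a root of the characteristic polynomial for all $\xi$, so it comes from $\mathcal C$. Every other branch, which we call curved, has nonzero Hessian almost everywhere.

For a curved branch and an integrable amplitude $\varphi$ supported where it is defined,
$$\sup_x\Big|\int e^{i(x\cdot\xi+\lambda\tau(\xi))}\varphi(\xi)\,d\xi\Big|\to0\qquad\text{as }\lambda\to\infty.\tag{4.8}$$
To see this, suppose first that $\varphi$ is smooth and supported in a ball on which a fixed second directional derivative of $\tau$ does not vanish. Van der Corput's lemma then gives $O(\lambda^{-1/2})$, uniformly in $x$. The general case follows by density in $L^1$.

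Define the radiation $R_\lambda$ and an approximate solution by
$$\hat R_\lambda(t)=\sum_{\tau\text{ curved}}e^{i\lambda t\tau}\bar\Sigma_\tau(t)\mathbf a,\qquad z^a_\lambda(t,x)=\sum_{c\in\mathcal C}y_c(t,x-\lambda ct)+R_\lambda(t,x).$$
Then $z^a_\lambda$ is the rescaling of $z^a:=z^a_1$, and $t^{1/4}\|z^a(t)\|_*\lesssim E_0$. We claim that for each fixed $t>0$, as $\lambda\to\infty$,

- (a) $R_\lambda(t)\to0$ in $L^{2d}$;
- (b) the Fourier transform of $\mathbf Q_j(z^a_\lambda,z^a_\lambda)(t)-\sum_c\mathbf Q_j(y_c,y_c)(t,\cdot-\lambda ct)$ tends to $0$ in $L^{d'}$.

The Fourier transforms of all summands of $z^a_\lambda(t)$ are dominated by one function in $L^{(2d)'}$, independent of $\lambda$. At the cost of a uniformly small error, we may truncate them to a bounded set on which this function is bounded.

The summands are then bounded in $L^2\cap L^\infty$, and the radiation tends to zero in $L^\infty$ by (4.8). This proves (a). It also shows that products involving the radiation tend to zero in $L^2$. So do products of two fixed functions translated with different velocities. All these products have Fourier support in a fixed ball, and $d'\le2$, so (b) follows.

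*Step 4: consistency.* We show that
$$\mathcal R(t)=\hat z^a(t)-\Sigma(t)\hat z_0-\int_0^t\Sigma(t-t')\mathcal Q(z^a,z^a)(t')\,dt'$$
is $o(t^{-1/4})$ in $L^{(2d)'}$. After scaling with $\lambda=\sqrt t$, this is a statement at time $1$ as $\lambda\to\infty$.

By (1.6), the rescaled datum $\lambda^{1-d}\hat z_0(\xi/\lambda)$ converges to $\mathbf a$ in $L^{d'}$ on each dyadic shell, with uniform bounds. By (4.7) and dominated convergence, the linear term is $\sum_\tau e^{i\lambda\tau}\bar\Sigma_\tau(1)\mathbf a+o(1)$.

In the integral term, (4.6) provides the integrable majorant $(1-t')^{-3/4}t'^{-1/2}$. By (b) and (4.7), this term equals
$$\sum_{c\in\mathcal C}\sum_\tau e^{i\lambda\tau}\int_0^1e^{-i\lambda t'(\tau+c\cdot\xi)}\,\bar\Sigma_\tau(1-t')\mathcal Q(y_c,y_c)(t')\,dt'+o(1).$$
By the Riemann–Lebesgue lemma, the terms with $\tau\ne-c\cdot\xi$ tend to zero for almost every $\xi$. They are dominated by $C\int_0^1e^{-\theta(1-t')|\xi|^2}|\mathcal Q(y_c,y_c)|\,dt'\in L^{(2d)'}$, so they tend to zero in norm. By Step 2, the surviving terms add up with the linear ones to $\hat z^a_\lambda(1)$.

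*Step 5: conclusion.* The function $\eta(t)=t^{1/4}\|z^W(t)-z^a(t)\|_*$ is bounded. By Step 4 and (4.6),
$$\eta(t)\le o(1)+CE_0\int_0^1(1-t')^{-3/4}t'^{-1/2}\eta(tt')\,dt'.$$
Fatou's lemma gives $\limsup\eta\le C'E_0\limsup\eta$. Hence $\eta(t)\to0$ when $E_0$ is small.

Together with (a) and Theorem 1.3, this proves the theorem for $p=2d$. The other exponents follow by interpolation, since all terms are $O(t^{-\gamma_p})$ in $L^p$ for every $d<p<\infty$. ∎

## Appendix A. Spectral stability of crystals: proof of Theorem 1.5

We keep Euclidean coordinates and work with $u$. Periodic functions have spectrum in $\Lambda^*$, and $\mathbb B$ is a fundamental parallelepiped of $\Lambda^*$ centered at $0$.

### A.1. Profiles

Let $\chi=\sum_{k\in S}e^{ik\cdot x}$. For $d=2$, the Fourier coefficients of $\chi^2$ at lengths $0,1,\sqrt3,2$ are $6,2,2,1$. For $d=3$, those at lengths $0,1,\sqrt2,\sqrt3,2$ are $12,4,4,2,1$. The coefficients of $\chi^2$ and $\chi^3$ on $S$ are therefore $(a_2,a_3)=(2,15)$ for $d=2$ and $(4,45)$ for $d=3$.

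We solve $(1+\Delta)^2U+\varepsilon^2(U^3-U)=\mathrm{const}$ among functions of mean $\psi$ that are invariant under the point group of $\Lambda^*$. Among invariant functions, the kernel of $(1+\Delta)^2$ is spanned by $\chi$. Lyapunov–Schmidt reduction gives a smooth solution $U=\psi+A\chi+O(\varepsilon^2)$ for each simple nonzero root of the familiar one-mode equation
$$3\psi^2-1+3a_2\psi A+a_3A^2=0.$$
With $\sigma=-\psi/A$, this equation reads $\psi^{-2}=3-3a_2/\sigma+a_3/\sigma^2$. The right-hand side has negative derivative for $0<\sigma<2a_3/(3a_2)$. The assumptions on $\psi$ thus provide a simple root with
$$\tfrac12<\sigma<5\quad(d=2),\qquad\tfrac52<\sigma<\tfrac{15}2\quad(d=3).$$

The function $(3(\psi+A\chi)^2-1)/(3A^2)$ has the following Fourier coefficients $T$.

| length | $0$ | $1$ | $\sqrt2$ | $\sqrt3$ | $2$ |
|---|---|---|---|---|---|
| $d=2$ | $2\sigma+1$ | $2-2\sigma$ | – | $2$ | $1$ |
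| $d=3$ | $4\sigma-3$ | $4-2\sigma$ | $4$ | $2$ | $1$ |

### A.2. Resonant modes

Let $S_\xi=\{k\in\Lambda^*:|k+\xi|=1\}$ and $\mathsf T_\xi=(T(|k-k'|))_{k,k'\in S_\xi}$.

**Lemma A.1.** *The matrix $\mathsf T_0$ is nonnegative, and its kernel consists of the linear functions of $k$. For $\xi\notin\Lambda^*$, the matrix $\mathsf T_\xi$ is positive definite.*

*Proof.* Let $d=2$. The matrix $\mathsf T_0$ is circulant. Its eigenvalues on the angular modes $0,\pm1,\pm2,3$ are
$$10-2\sigma,\quad0,\quad4\sigma-2,\quad6\sigma.$$
A unit circle through two lattice points is centered at a lattice point. Thus for $\xi\notin\Lambda^*$ the set $S_\xi$ has at most one element, and $T(0)>0$.

Let $d=3$. With $i,j,l$ distinct, the functions $1$, $k_i$, $k_ik_j$, $k_i^2-k_j^2$ and $k_i(k_j^2-k_l^2)$ span all functions on $S$. They are eigenvectors of $\mathsf T_0$, with respective eigenvalues
$$30-4\sigma,\quad0,\quad4\sigma-10,\quad8\sigma-6,\quad8\sigma-8.$$

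Now take $\xi\notin\Lambda^*$. We first show that $S_\xi$ is coplanar. Rescale $\Lambda^*$ to the integer vectors with even coordinate sum, so that the sphere has radius $\sqrt2$ and a center $c$ outside the lattice. Suppose that, after a lattice translation, it contains $0$ and three independent lattice vectors $k^1,k^2,k^3$.

Then $c\cdot k^i=|k^i|^2/2\in\mathbb Z$. The determinant of the $k^i$ is even. Its modulus is at most six times the volume of the inscribed regular tetrahedron, hence less than $9$. Therefore $24c\in\mathbb Z^3$.

A sum of three squares that is divisible by $4$ has only even terms. Since $|c|^2=2$, we get $3c\in\mathbb Z^3$ with $|3c|^2=18$. As $c$ is not a lattice point, $3c$ is a signed permutation of $(4,1,1)$.

For every lattice point $k$ on the sphere, $3(c-k)$ has squared length $18$ and is congruent to $3c$ modulo $3$. It is thus a signed permutation of $(4,1,1)$ with prescribed signs. This leaves three possibilities, a contradiction.

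Returning to the original scale, $S_\xi$ lies on a circle. Its mutual distances belong to $\{1,\sqrt2,\sqrt3\}$, since a distance $2$ would put the center on the lattice.

If $S_\xi$ has at most three points, no point is at distance $\sqrt2$ from both others, as these would then be at least $2$ apart. The off-diagonal absolute row sums are at most $\max(4\sigma-8,2\sigma,6)<4\sigma-3$. Hence $\mathsf T_\xi>0$.

For four points, Ptolemy's identity with these distances can only read $2=1+1$ or $3=1+2$. The points then form a unit square or a $1\times\sqrt2$ rectangle. There is no fifth point, because three vertices of a rectangle determine the fourth. The eigenvalues are
$$9,\ 4\sigma-7,\ 4\sigma-7,\ 8\sigma-7\qquad\text{and}\qquad2\sigma+7,\ 2\sigma-5,\ 6\sigma-5,\ 6\sigma-9,$$
respectively. All are positive. ∎

### A.3. Diffusive stability

We have $L_\xi=\Delta_\xi\mathcal H_\xi$, where $\mathcal H_\xi=(1+\Delta_\xi)^2+\varepsilon^2(3U^2-1)$. The first term of $\mathcal H_\xi$ is diagonal in Fourier series, with entries $d_k(\xi)=(|k+\xi|^2-1)^2\ge0$.

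Fix $\xi_*\in\mathbb B$, and split $g=g^\parallel+g^\perp$ into its modes inside and outside $S_{\xi_*}$. Suppose that $g^\parallel\perp\ker\mathsf T_{\xi_*}$. For $\xi$ near $\xi_*$ and $\varepsilon$ small, Lemma A.1 and the Cauchy–Schwarz inequality give
$$\langle\mathcal H_\xi g,g\rangle\gtrsim\varepsilon^2\|g\|_{L^2}^2+\|g^\perp\|_{H^2}^2.\tag{A.1}$$
The constant and the neighborhood do not depend on $\varepsilon$. By compactness, this treats all $\xi$ outside any fixed neighborhood of $0$.

Near $\xi_*=0$, write $g=a\cdot\nabla U+g_1$ with $g_1^\parallel\perp\ker\mathsf T_0$, and let $\hat g_k$ be the Fourier coefficients of $g$. Since $\mathcal H_0\partial_jU=0$,
$$\langle\mathcal H_\xi g,g\rangle=\langle\mathcal H_0g_1,g_1\rangle+\sum_{k\in S}d_k(\xi)|\hat g_k|^2+\sum_{k\notin S}\big(d_k(\xi)-d_k(0)\big)|\hat g_k|^2.$$
The first term is controlled by (A.1).

The set $S$ is not contained in the union of two hyperplanes through $0$. Hence $\sum_{k\in S}(k\cdot\xi)^2|k\cdot a|^2\gtrsim|\xi|^2|a|^2$. The second term, being at least $\varepsilon^2$ times itself, is therefore at least
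$$c\,\varepsilon^2|\xi|^2|a|^2-C\varepsilon^2|\xi|^2\|g_1\|_{L^2}^2.$$

In the third term, $(a\cdot\nabla U)^\perp=O(\varepsilon^2|a|)$, and the moduli of its Fourier coefficients are even in $k$. Its contribution linear in $\xi$ thus cancels. The third term is bounded in modulus by
$$C\big(\varepsilon^4|\xi|^2|a|^2+\varepsilon^2|\xi||a|\,\|g_1^\perp\|_{H^2}+|\xi|\,\|g_1^\perp\|_{H^2}^2\big).$$

All negative terms are absorbed when $\xi$ and $\varepsilon$ are small, independently of each other. For each fixed small $\varepsilon$ we conclude that, on all of $\mathbb B$,
$$\langle\mathcal H_\xi g,g\rangle\ge c_\varepsilon\big(|\xi|^2|a|^2+\|g_1\|_{L^2}^2\big)\ge c'_\varepsilon|g|_\xi^2.\tag{A.2}$$

For $\xi\ne0$, let $\|g\|_-^2=\langle(-\Delta_\xi)^{-1}g,g\rangle$. Then
$$|\xi|\,\|g\|_-\simeq|\xi|\,\|g\|_{H^{-1}}+|\mathcal Mg|\lesssim|g|_\xi.$$
Along $\partial_tg=L_\xi g$, estimate (A.2) gives
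$$\frac d{dt}\|g\|_-^2=-2\langle\mathcal H_\xi g,g\rangle\le-2\theta|\xi|^2\|g\|_-^2.$$
Uniformly in $\xi$, the operator $e^{L_\xi}$ maps $H^{-1}$ to $L^2$, and $e^{tL_\xi}$ is bounded on $L^2$ for $t\le1$. This proves (D1).

On functions of mean zero, $L_0$ is self-adjoint for the $\dot H^{-1}$ inner product, with quadratic form $-\langle\mathcal H_0g,g\rangle$. By (A.2) it is nonpositive, with kernel $\{a\cdot\nabla U\}$. This proves (D2). ∎

For sharpness, note that the eigenvalue $4\sigma-2$, respectively $4\sigma-10$, of $\mathsf T_0$ is negative below the lower endpoint. The form $\langle\mathcal H_0g,g\rangle$ is then negative on a function of mean zero, so $L_0$ has a positive eigenvalue.
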